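\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem*{Corollaryx}{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mb}{\overline{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Gal}{Gal}
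\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\gr}{gr}

\title{Point counts of smooth plane curves and cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the number of smooth plane curves of degree $d$ over $\FF_q$ is a polynomial in $q$ if and only if $d\leq5$, and that the number of smooth cubic fourfolds is not a polynomial in $q$. The proof uses the reflection arrangements attached to rigid singular hypersurfaces, together with a sieve in the case of sextics.
\end{abstract}
\maketitle

\section{Introduction}

One of the most basic enumerative questions over a finite field is how many hypersurfaces of a given degree are smooth. Let $U_{n,d}$ be the scheme of forms of degree $d$ which define a smooth hypersurface in $\PP^n$. We say that it has \emph{polynomial count} if $|U_{n,d}(\FF_q)|$ is given by a single polynomial in $q$ outside finitely many characteristics.

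Poonen \cite{poonen} found the asymptotics of $|U_{n,d}(\FF_q)|$ as $d$ grows, but exact formulas are rare, and the classical ones are polynomials. For plane cubics, quartics and quintics the quotient $|U_{2,d}(\FF_q)|/|\GL_3(\FF_q)|$ equals
\[
q,\qquad q^6+1,\qquad q^{12}.
\]
The last two values come from work of Looijenga \cite{loo93}, Bergstr\"om \cite{bergstrom} and Gorinov \cite{gorinov}. We know of no published result deciding whether this continues for any $d\geq6$. For cubic surfaces the corresponding quotient is $q^4$, by a theorem of Vassiliev \cite{vassiliev}. For cubic fourfolds the count for $q=2$ was obtained by computer in \cite{akpw}.

\subsection{The main results}
We settle the question for plane curves of every degree and for cubic fourfolds.

\begin{Theorem}\label{theo:plane}
The space $U_{2,d}$ of smooth plane curves of degree $d$ has polynomial count if and only if $d\leq5$.
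\end{Theorem}

\begin{Theorem}\label{theo:cubic}
The space $U_{5,3}$ of smooth cubic fourfolds does not have polynomial count.
\end{Theorem}

In each case we identify an obstruction. For $n\geq 2$ and $d\geq3$ let $M_{n,d}=U_{n,d}/\GL_{n+1}$ be the coarse moduli space over $\QQ$, and let $\nu$ be its dimension. We write
\[
V_{n,d}=W_0\HH^\nu_c(M_{n,d}\otimes\Qb,\QQ_\ell)
\]
for the weight zero part of its middle cohomology.

\begin{Theorem}\label{theo:precise}
The following statements hold.
\begin{enumerate}
\item Let $d\geq7$ with $d\neq8$, and let $p$ be a prime modulo which $-2$ has order $d-3$. Then $V_{2,d}$ is ramified at $p$.
\item Complex conjugation acts non-trivially on $V_{2,8}$ and on $V_{5,3}$.
\item The coefficient of $x^{19}y^{10}$ in the Hodge--Deligne polynomial of $U_{2,6}$ is $1$.
\end{enumerate}
\end{Theorem}

A prime as in (1) always exists, by Zsigmondy's theorem \cite{zsigmondy}. For $d=7,9,10,11$ one can take $p=5,7,43,17$. The term in (3) comes from the cusp form of weight $10$ for $\Gamma_0(2)$.

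\subsection{Some applications}
The first consequence is that allowing the polynomial to depend on a residue class does not help unless the modulus grows with $d$.

\begin{Corollaryx}
Let $d$ and $p$ be as in Theorem~\ref{theo:precise}(1). If $|U_{2,d}(\FF_q)|$ is a polynomial in $q$ on each residue class modulo $e$, then $p$ divides $e$.
\end{Corollaryx}
\begin{proof}
By Lemma~\ref{lem:count} the Galois action on $V_{2,d}$ factors through $\Gal(\QQ(\mu_e)/\QQ)$.
\end{proof}

The second is that these moduli spaces have no analogue of the Deligne--Mumford compactification over the integers.

\begin{Corollaryx}
The moduli stack of smooth plane curves of degree $d\geq7$ is not the complement of a relative normal crossings divisor in a smooth proper Deligne--Mumford stack over $\ZZ$. The same holds for the moduli stack of smooth cubic fourfolds.
\end{Corollaryx}
\begin{proof}
The representation $V_{n,d}$ has finite image and is independent of $\ell$ (see Section~\ref{sec:counts}). Given such a compactification it would be unramified at every prime, hence trivial by Minkowski's theorem.
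\end{proof}

We also obtain $\HH^{20}(M_{5,3}(\CC),\QQ)\neq0$, whereas the moduli space of smooth cubic surfaces has the rational cohomology of a point \cite{vassiliev,ps}.

\subsection{Sketch of the proof}
Since $M_{n,d}$ is affine, weight zero occurs in only one degree of its compactly supported cohomology. It therefore cannot cancel in the trace formula, and it is enough to find one class in $V_{n,d}$ which is moved by the Galois group.

Consider a hypersurface with singularities of types $A_1$ and $D_{2k}$ which impose $\nu$ independent conditions. Near such a point the moduli space is a finite quotient of the complement of a reflection arrangement, and the top cohomology of this complement gives a candidate class. We show in Section~\ref{sec:arr} that all relations between these classes come from the one-parameter families in which a single condition is dropped. We therefore need a rigid hypersurface which is arithmetically more complicated than each of these families.

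For plane curves we take a nodal cubic together with a closed polygon of $d-3$ tangent lines. The vertices are roots of unity whose order is divisible by $p$, while every neighbouring family is defined over a field unramified at $p$. In degree $8$ the MacLane arrangement replaces the polygon. For cubic fourfolds we use a $D_{20}$ singularity, found through the period map. Sextics need a different argument, a sieve over singular points, which is given in Section~\ref{sec:sextics}.

\subsection{Further comments}
The analogue of Theorem~\ref{theo:plane} for $\mathcal M_g$, where the threshold is $g\leq8$, is due to Canning, Larson, Payne and Willwacher \cite{clpw}, who also argue one weight at a time. The use of arrangement complements to compute the cohomology of moduli spaces goes back to Looijenga \cite{loo93}, who found a weight zero class for plane quartics. Our sign rule is the counterpart for Dynkin diagrams of the rule for graphs used by Chan, Galatius and Payne \cite{cgp}. The sieve is the arithmetic form of Vassiliev's method \cite{vassiliev}, as used in \cite{bergstrom,wennink}.

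We do not determine the point counts themselves, nor do we exclude that those for $d\geq7$ or for cubic fourfolds are polynomial on residue classes.

\section{Point counts and weights}\label{sec:counts}

Fix $n\geq2$ and $d\geq3$ and write $U$, $M$, $V$ for $U_{n,d}$, $M_{n,d}$, $V_{n,d}$. Cohomology is taken over $\Qb$ with coefficients in $\QQ_\ell$, and we fix an embedding $\Qb\subset\CC$. The weight zero part of compactly supported cohomology is computed from the connected components of the terms of a simplicial resolution. Hence the Galois action on $V$ has finite image and is independent of $\ell$.

\begin{Lemma}\label{lem:count}
Suppose that $|U(\FF_q)|$ agrees with a polynomial for all large primes $q\equiv1\bmod e$. Then $\Gal(\Qb/\QQ(\mu_e))$ acts trivially on $V$.
\end{Lemma}
\begin{proof}
Stabilisers are finite, so Lang's theorem gives
\[
|U(\FF_q)|=|\GL_{n+1}(\FF_q)|\cdot|M(\FF_q)|
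\]
in large characteristic. A rational function with integer values at infinitely many integers is a polynomial, so $|M(\FF_q)|$ is also a polynomial on these primes. By the trace formula and Chebotarev's theorem, the virtual representation $\sum(-1)^i\HH^i_c(M)$ of $\Gal(\Qb/\QQ(\mu_e))$ is a combination of Tate twists of the trivial one. Its weight zero part is therefore trivial.

Since $M$ is affine with quotient singularities, $\HH^i_c(M)=0$ for $i<\nu$. For $i>\nu$ the Frobenius eigenvalues on $\HH^i_c(M)$ are divisible by $q^{i-\nu}$ \cite[Exp.~XXI, \S5]{sga7}. So the weight zero part is $(-1)^\nu V$.
\end{proof}

\section{Reflection arrangements at the boundary}\label{sec:arr}

Let $\iota:M\to\Mb$ be the GIT compactification and put $\cP=\iota_!\QQ_\ell[\nu]$. This is a perverse sheaf with $\HH^0(\Mb,\cP)=\HH^\nu_c(M)$. It is of geometric origin, so it has a Galois-stable weight filtration with geometrically semisimple graded pieces \cite[\S\S5--6]{bbd}. This is also its weight filtration as a mixed Hodge module \cite{saito}, and can be computed in analytic charts.

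\subsection{The local model}
Let $R$ be a root system of rank $r$ with components of types $A$ and $D$. Let $W(R)$ be its Weyl group, $\hh$ the reflection representation and $\hh^\circ$ the complement of the mirrors. The group $\HH^r_c(\hh^\circ)$ has weight zero and depends functorially on the intersection lattice \cite{os}. We put
\[
\eps(R)=\HH^r_c(\hh^\circ)^{W(R)},
\]
and call $R$ \emph{even} if all of its components have type $A_1$ or $D_{2k}$.

\begin{Lemma}\label{lem:sign}
If $R$ is not even then $\eps(R)=0$. If $R$ is even then $\eps(R)$ is a line, on which an automorphism of the Dynkin diagram acts by its sign as a permutation of the vertices.
\end{Lemma}
\begin{proof}
By Brieskorn \cite{brieskorn}, the Poincar\'e polynomial of $\hh^\circ/W(R)$ is $1+t$ in types $A_k$ and $D_{2k+1}$, and $(1+t)(1+t^{2k-1})$ in type $D_{2k}$. Poincar\'e duality and the K\"unneth formula give the dimensions. They also show that exchanging two isomorphic components of rank $s$ acts by $(-1)^s$. It remains to consider the flip of $D_{2k}$, for $k\geq2$. The quotient of $\hh^\circ/W(D_{2k})$ by the flip is the space of monic squarefree polynomials of degree $2k$, whose Poincar\'e polynomial is $1+t$. So the flip acts by $-1$.
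\end{proof}

\begin{Definition}
A \emph{chart of type $R$} at $x\in\Mb$ identifies a neighbourhood of $x$ with a neighbourhood of the origin in $(\hh\times\CC^j)/G$, so that $M$ corresponds to the complement of the mirrors. Here $G$ is a finite linear group which contains $W(R)$ and permutes the mirrors. We put $\eps_x=\eps(R)^G$. We call $x$ \emph{rigid} if $j=0$ and $R$ is even.
\end{Definition}

Let $x$ be rigid. Up to $W(R)$, a line in $\hh$ which is an intersection of mirrors is obtained by deleting one vertex of the Dynkin diagram. The remaining diagram is even exactly when we remove a component $A_1$, or replace a component $D_{2k}$ by $A_1+D_{2k-2}$, where $D_2=2A_1$. So there is one such line for each component of $R$. The irreducible curves in $\Mb$ having the images of these lines as branches will be called \emph{adjacent} to $x$. On a dense open subset of an adjacent curve $Y$, the spaces $\eps_y$ form a local system $\eps_Y$ of rank at most one.

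\begin{Lemma}\label{lem:local}
Near a rigid point $x$, the sheaf $W_0\cP$ is the skyscraper $\eps_x$, and $\gr^W_1\cP$ is the sum of the intersection complexes of the $\eps_Y$ for $Y$ adjacent to $x$.
\end{Lemma}
\begin{proof}
Let $\cP_\hh$ be the extension by zero of $\QQ_\ell[\nu]$ from $\hh^\circ$ to $\hh$. Its resolution by constant sheaves on the intersections $F$ of mirrors \cite[\S2]{loo93} gives
\[
\gr^W_i\cP_\hh=\bigoplus_{\dim F=i}\QQ_{\ell,F}[i]\otimes\HH^{\nu-i}_c\big((\hh/F)^\circ\big),
\]
where $(\hh/F)^\circ$ is the complement of the mirrors containing $F$. Locally $\cP$ is the $G$-invariant part of the direct image of $\cP_\hh$. This operation is exact and preserves purity, so the claim follows from Lemma~\ref{lem:sign}.
\end{proof}

In our applications the Galois elements $\sigma$ that we use lift to isomorphisms between charts. Such a lift matches up the mirrors, and so induces an isomorphism of Dynkin diagrams. By functoriality in the intersection lattice, this isomorphism gives the map $\sigma:\eps_x\to\eps_{\sigma x}$.

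\subsection{From local to global classes}

\begin{Proposition}\label{prop:criterion}
Let $I\subset\Gal(\Qb/\QQ)$ be a closed subgroup and let $X$ be a finite $I$-stable set of rigid points. Put
\[
A=\bigoplus_{x\in X}\eps_x,\qquad B=\bigoplus_Y\HH^0(\eps_Y),
\]
where $Y$ runs over the curves adjacent to a point of $X$. If $I$ acts non-trivially on $A$ and trivially on $B$, then it acts non-trivially on $V$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:local} we may regard $A$ as a perverse subsheaf of $\cP$. This gives an $I$-equivariant exact sequence
\[
\HH^{-1}(\Mb,\cP/A)\xrightarrow{\ \partial\ }A\longrightarrow\HH^\nu_c(M).
\]
As $\Mb$ is proper, $\HH^{-1}(\Mb,\cP/W_1\cP)$ has weights at least $1$. Since $A$ has weight zero, the image of $\partial$ is already the image of $\HH^{-1}(\Mb,W_1\cP/A)$.

Now $W_0\cP$ is the direct sum of $A$ and a sheaf supported away from $X$. So the morphism $W_1\cP/A\to A[1]$ factors through $\gr^W_1\cP$, and it vanishes on the summands whose support misses $X$. By Lemma~\ref{lem:local}, the cohomology in degree $-1$ of the remaining summands is $B$. Hence the image of $\partial$ is a quotient of $B$ and lies in $A^I$.

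It follows that $A/A^I$ is a subquotient of $V$. The group $I$ acts on $A$ through a finite quotient, so it acts non-trivially on $A/A^I$.
\end{proof}

\subsection{Charts for plane curves}
Let $n=2$ and $d\geq7$. A singularity $D_{2k}$ has local equation $xy(y-x^{k-1})=0$. We call its two mutually tangent branches \emph{outer}; for $k=2$ all three branches are called outer. By $\Aut(C)$ we mean the group of projective automorphisms.

\begin{Lemma}\label{lem:plane}
Let $C$ be a plane curve of degree $d$ over $\Qb$ with simple singularities forming an even root system $R$ of rank $\nu$. Suppose that every locally trivial first order deformation of $C$ in $\PP^2$ comes from $\PGL_3$.
\begin{enumerate}
\item The point $[C]\in\Mb$ is rigid of type $R$, with $G/W(R)=\Aut(C)$.
\item At $[C]$ and at general points of the adjacent curves, Galois elements lift to the charts. Galois elements and projective isomorphisms act on Dynkin diagrams as they do on singular points and outer branches.
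\end{enumerate}
\end{Lemma}
\begin{proof}
The log canonical threshold of $C$ exceeds $1/2>3/d$, so $C$ is stable \cite{hacking,kimlee}. Thus $\Mb$ is locally the quotient by $\Aut(C)$ of a smooth slice of dimension $\nu$. The slice maps to the product of the miniversal deformation spaces of the singularities. This product is $\hh/W(R)$, with discriminant the image of the mirrors \cite{slodowy}. The hypothesis says that the map is injective on tangent spaces, so it is \'etale.

The cover $\hh\to\hh/W(R)$ is locally the universal one with ramification of order at most two along the discriminant. Hence isomorphisms of curves, including semilinear ones, lift to it. By openness of versality the same holds at general points of the adjacent curves.

The components of $R$ correspond to the singular points. The vertices of $D_{2k}$ moved by diagram automorphisms correspond, by deletion, to the strata of type $A_{2k-1}$ in the miniversal deformation. These in turn correspond to the outer branches: the stratum attached to the branch $y=0$ is the deformation $y\,(x(y-x^{k-1})+ty)=0$, in which that branch remains a component.
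\end{proof}

We say that an adjacent curve $Y$ \emph{splits} over a number field $K$ if it is dominated by a geometrically irreducible $K$-curve carrying a family of plane curves whose singular points and outer branches are all rational over the function field. By Lemma~\ref{lem:plane}, the pullback of $\eps_Y$ to that curve is then constant over $K$. So $\Gal(\Qb/K)$ preserves $Y$ and acts trivially on $\HH^0(\eps_Y)$.

\section{Plane curves of degree at least seven}\label{sec:polygons}

\subsection{Tangential polygons}
Let $E_0$ be the nodal cubic parametrised by $t\mapsto(t:t^2:1-t^3)$. Its smooth locus is $\mathbb G_m$. Three smooth points are cut out by a line, and six by a conic, exactly when their product is $1$. In particular the tangent at $t$ meets $E_0$ again at $t^{-2}$. The projective automorphisms of $E_0$ are the maps $t\mapsto\omega t^{\pm1}$ with $\omega^3=1$.

\begin{Lemma}\label{lem:concurrent}
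The tangents to $E_0$ at three distinct roots of unity $a,b,c$ of odd order are not concurrent.
\end{Lemma}
\begin{proof}
The tangent at $t$ has line coordinates $(t^2+2t^{-1}:-2t-t^{-2}:-1)$. So if the three tangents are concurrent, then $a,b,c$ are roots of a non-zero polynomial $\beta t^4+2\alpha t^3+\gamma t^2+2\beta t+\alpha$. Write it as $(t^3-e_1t^2+e_2t-e_3)(\beta t+\delta)$, where the $e_i$ are the elementary symmetric functions of $a,b,c$. Comparing coefficients gives $(1+2e_3)\delta=e_1\beta$ and $e_2\delta=(2+e_3)\beta$. Hence $e_1e_2=(1+2e_3)(2+e_3)$, that is,
\[
(a+b)(b+c)(c+a)=2(1+abc)^2 .
\]
The left side is an algebraic unit, because $1+\eta$ is a unit for every root of unity $\eta\neq1$ of odd order. The right side is divisible by $2$, a contradiction.
\end{proof}

Put $m=d-3\geq4$ and $a_k=1-(-2)^k$. Let $p$ be a prime modulo which $-2$ has order $m$. Then $p\equiv1\bmod m$, and $p$ divides $a_m$ but no $a_k$ with $0<k<m$.

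Let $\zeta$ be a root of unity of order $|a_m|$. The points $t_k=\zeta^{(-2)^k}$ for $k\in\ZZ/m\ZZ$ are distinct, and the tangent $L_k$ at $t_k$ passes through $t_{k+1}$. We set
\[
C_\zeta=E_0\cup L_0\cup\dots\cup L_{m-1}.
\]

\begin{Lemma}
The point $[C_\zeta]$ is rigid.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:concurrent}, the singularities are a $D_6$ at each $t_k$, the node of $E_0$, and one node for each pair of non-consecutive lines. The total rank is
\[
6m+1+\frac{m(m-3)}2=\binom{m+5}2-9=\nu.
\]
A locally trivial first order deformation deforms each component and preserves the singularities and contacts. The cubic stays nodal, so after a projective transformation it is constant. The deformed vertices still satisfy $t_{k+1}=t_k^{-2}$. Hence $t_0^{a_m}=1$ and they are constant too. Now apply Lemma~\ref{lem:plane}.
\end{proof}

Let $X$ be the set of all the points $[C_\zeta]$, and let $I$ be an inertia group at $p$.

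\begin{Proposition}\label{prop:A}
If $m\neq5$, then $I$ acts non-trivially on $A=\bigoplus_{x\in X}\eps_x$.
\end{Proposition}
\begin{proof}
Let $h=|a_m|/3$ be the order of $\zeta^3$. An isomorphism $C_{\zeta^c}\to C_\zeta$ is an automorphism of $E_0$ sending $\zeta^c$ to some $t_k$. It exists exactly when $c\equiv\pm(-2)^k\bmod h$, and it shifts the indices by $k$.

The shift by one permutes the vertices of the diagrams $D_6$ in six cycles of length $m$, which is an even permutation. If $m$ is even, it permutes the pairs of non-consecutive lines in $m/2-2$ cycles of length $m$ and one of length $m/2$, which is an odd permutation. If $m$ is odd, the shift has odd order. So its sign is $(-1)^{m-1}$.

We check that $\eps_x\neq0$. Since $p\mid h$, an automorphism of $C_\zeta$ with non-zero shift has $k=m/2$ and $h\mid1+(-2)^{m/2}$. As $a_m=a_{m/2}(1+(-2)^{m/2})$, this forces $m=4$. Then $k=2$ and the sign is $+1$.

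It follows that a Galois element with $\zeta\mapsto\zeta^c$ fixes a generator of $\eps_{[C_\zeta]}$ exactly when $c$ lies in the subgroup $\Gamma=\langle-1,4\rangle$ of $(\ZZ/h\ZZ)^*$. Write $h=p^ih'$ with $p\nmid h'$. The group $I$ realises every $c\equiv1\bmod h'$, and we must find such a $c$ outside $\Gamma$.

If $4\mid m$, then $\Gamma$ consists of squares modulo $p$, and we take a non-square. Otherwise $4$ has odd order modulo $h$, so $-1$ is the only element of order two in $\Gamma$. If $h'>1$, we take $c\equiv-1\bmod p^i$. If $h'=1$, then $m$ is odd, since otherwise $|a_{m/2}|/3>1$ would divide $h'$. Hence $m\geq7$ and
\[
|(\ZZ/h\ZZ)^*|\geq\tfrac45\cdot\tfrac13(2^m+1)>2m\geq|\Gamma|.\qedhere
\]
\end{proof}

\subsection{The adjacent curves}
Let $K$ be the field generated by the roots of unity of order $|a_2a_3\cdots a_{m-2}|$. It is unramified at $p$.

\begin{Proposition}\label{prop:B}
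Every curve adjacent to $[C_\zeta]$ splits over $K$.
\end{Proposition}
\begin{proof}
There is one adjacent branch for each singular point. After shifting the indices there are three cases. In each we give a one-parameter family through $C_\zeta$ which deforms the chosen singularity as required and preserves the others.

\emph{The point $t_{m-1}$.} Put $t_k=u^{(-2)^k}$ for $0\leq k<m$, with $u$ a variable. Take the tangents at $t_0,\dots,t_{m-2}$ and the chord joining $t_{m-1}$ to $t_0$. The $D_6$ at $t_{m-1}$ becomes $A_1+D_4$. All singular points and outer branches are rational over $\QQ(u)$.

\emph{The node of $E_0$.} Take an elliptic curve in Weierstrass form, a point $P$ of order $|a_m|$, and the tangents at the points $(-2)^kP$. The base is the modular curve $Y_1(|a_m|)$, which is geometrically irreducible over $\QQ$, and the Tate curve shows that $C_\zeta$ occurs at a cusp. Again all singular points and outer branches are rational over the function field.

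\emph{The node $L_{r-1}\cap L_{m-1}$, where $m=r+s$ and $r,s\geq2$.} Consider two chains of points
\[
t_k=u^{(-2)^k}\quad(0\leq k<r),\qquad t_{r+k}=v^{(-2)^k}\quad(0\leq k<s).
\]
Keep the tangents $L_k$ for $k\neq r-1,m-1$. Replace the other two by the conic $Q$ which cuts out the divisor $2[t_{r-1}]+[t_r]+2[t_{m-1}]+[t_0]$. This conic exists when $u^{a_r}v^{a_s}=1$. Let $g=\gcd(a_r,a_s)$. The component of this locus through $C_\zeta$ is
\[
T:\quad u^{a_r/g}\,v^{a_s/g}=\xi
\]
for some $\xi\in\mu_g$. It is geometrically irreducible and defined over $K$. The general conic $Q$ is smooth, since a line pair near $L_{r-1}\cup L_{m-1}$ would close up the polygon and force $u=\zeta$.

Call a line $L_k$ \emph{far} if its general position in the family contains none of $t_0,t_{r-1},t_r,t_{m-1}$. Far lines occur only in chains of length at least $4$. A line which is not far meets $Q$ in one rational point, hence in two. So all singular points and outer branches are rational over $K(T)$, except possibly the intersections of $Q$ with far lines. Ordering these pairs of points defines a finite \'etale cover $\widetilde T$ of the open subset of $T$ where every far line meets $Q$ in two distinct points. It suffices to find a $K$-point of this open subset whose fibre consists of $K$-points. Every geometric component of $\widetilde T$ then contains a $K$-point, and so is defined over $K$.

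If $r=s\leq3$ there are no far lines. In the other cases we choose a point of $T$ with $u^{a_r}=v^{a_s}=1$, as follows.
\begin{itemize}
\item Let $r\neq s$. Since $g$ is odd, $\xi$ is a product of two primitive $g$-th roots of unity. So we can take $u$ and $v$ of orders exactly $|a_r|$ and $|a_s|$.
\item Let $r=s\geq4$. Then $T$ is given by $uv=\eta$, where $\eta=\zeta^{1+(-2)^r}$ has order $|a_r|$. We take $(u,v)=(\eta^3,\eta^{-2})$. The order of $u$ is still divisible by a prime modulo which $-2$ has order $r$.
\end{itemize}
In both cases $u$ and $v$ have different orders, so the two chains are disjoint. A chain of length at least $4$ consists of distinct points. Each chain now closes up on itself, and $Q$ is the union of the tangents at $t_{r-1}$ and $t_{m-1}$. By Lemma~\ref{lem:concurrent}, every far line meets these two tangents in two distinct points, and both points are $K$-rational.
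\end{proof}

Since $I$ fixes $K$, Propositions~\ref{prop:criterion}, \ref{prop:A} and \ref{prop:B} prove Theorem~\ref{theo:precise}(1).

\subsection{Octics}

\begin{Proposition}\label{prop:octic}
Complex conjugation acts non-trivially on $V_{2,8}$.
\end{Proposition}
\begin{proof}
Consider the MacLane arrangement, given in affine coordinates by
\[
C:\quad(x^3-1)(y^3-1)(x^2+xy+y^2)=0,
\]
and let $\omega$ be a primitive cube root of unity. There are eight points of type $D_4$: two at infinity, and the points $(\omega^i,\omega^j)$ with $i\not\equiv j$. There are four nodes: the origin and the points $(\omega^i,\omega^i)$. The total rank is $36=\nu$. The group $\Aut(C)$ is $\SL_2(\FF_3)$, and it is transitive on the triple points and on the nodes (see \cite{accm}).

Any deformation of the eight lines which preserves the triple points can be brought to the form
\begin{equation}\label{eq:maclane}
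x(x-1)(x-t)\,y(y-1)(y-t)\,(y-x)\,\big(y-1-(t-1)x\big)=0.
\end{equation}
For general $t$ this curve has seven triple points. The eighth, at $(t,0)$, imposes the reduced equation $t^2-t+1=0$. So $[C]$ is rigid by Lemma~\ref{lem:plane}. As $\SL_2(\FF_3)$ has no subgroup of index two, $\eps_{[C]}\neq0$.

Complex conjugation flips both diagrams $D_4$ at infinity and exchanges the other six in pairs. It also exchanges exactly two nodes. So it acts on $\eps_{[C]}$ by $-1$.

By transitivity there are two adjacent curves to consider. The first is the family \eqref{eq:maclane}, which splits over $\QQ$. The second smooths the node at the origin, and is given by
\[
f_t(x)\,f_t(y)\,\frac{f_t(x)-f_t(y)}{x-y}=0,\qquad f_t(x)=x^3+tx-1.
\]
Its singular points and outer branches are rational over the splitting field of $f_t$ over $\QQ(t)$. The Galois group of $f_t$ over $\Qb(t)$ is $S_3$, so this is the function field of a geometrically irreducible curve over $\QQ$. Hence this adjacent curve also splits over $\QQ$, and Proposition~\ref{prop:criterion} applies.
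\end{proof}

\section{Plane sextics}\label{sec:sextics}

By a \emph{counting function} we mean a $\ZZ[q^{-1}]$-linear combination of functions $|X(\FF_q)|$, with $X$ of finite type over $\ZZ$, considered outside finitely many characteristics. By a theorem of Katz \cite{katz}, the corresponding combination of Hodge--Deligne polynomials depends only on the function; the function $q$ gives $xy$. We call a counting function \emph{negligible} if the coefficient of $x^{19}y^{10}$ vanishes, and we write $\equiv$ for equality up to negligible functions. Geometric statements below are proved in characteristic zero and spread out.

For a finite Frobenius-stable set $S\subset\PP^2(\overline\FF_q)$ with $j$ orbits, put $\mu(S)=(-1)^j$. For a subvariety $X$ with zeta function $Z(X,t)$ we then have
\[
\sum_{S\subset X}\mu(S)t^{|S|}=Z(X,t)^{-1}.
\]
Up to the factor $(-1)^{|S|}$, the number $\mu(S)$ is the sign of Frobenius on $S$. So a sum of $\mu(S)$ over a family is, up to sign, the difference between the point counts of the base and of a double cover. In particular it is negligible if the base has dimension at most $18$. Laurent polynomials in $q$ are negligible as well.

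\subsection{Sums over cubics}

\begin{Lemma}\label{lem:cubics}
Let $E$ run over the smooth plane cubics over $\FF_q$, let $S\subset E$ have nine points, and let $H$ be the class of a line. Then $\sum_E\sum_S\mu(S)$ is a polynomial in $q$, and
\[
\sum_E\ \sum_{2S\sim6H}\mu(S)=|\PGL_3(\FF_q)|\,(a(q)+3),
\]
where $a(q)$ is the trace of Frobenius on the motive of the weight $10$ cusp form for $\Gamma_0(2)$. Its Hodge--Deligne polynomial is $x^9+y^9$.
\end{Lemma}
\begin{proof}
Let $\tau_k$ be the trace of Frobenius on $\mathrm{Sym}^k\HH^1(E)$. We have
\[
Z(E,t)^{-1}=1-|E(\FF_q)|\sum_{k\geq0}\tau_kt^{k+1},
\]
so $\sum_S\mu(S)=-|E(\FF_q)|\tau_8=\tau_9-(1+q)\tau_8+q\tau_7$. The $L$-function of a character of the divisor class group which is non-trivial in degree zero equals $1$. Hence every rational divisor class of degree $9$ contributes the same amount $-\tau_8$ to this sum. The classes with $2S\sim6H$ correspond to the rational $2$-torsion points of the Jacobian.

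An elliptic curve $J$ is the Jacobian of $|\PGL_3(\FF_q)|/|\Aut J|$ plane cubics. Our sums are therefore sums over the modular stacks of levels $1$ and $\Gamma_0(2)$. By Eichler--Shimura \cite{deligne}, the weighted sum of $\tau_k$ over either stack vanishes for odd $k$. For even $k>0$ it is minus the number of cusps, minus the trace on the motive of cusp forms of weight $k+2$. In level $1$ there is one cusp and no cusp form of weight $10$. For $\Gamma_0(2)$ there are two cusps and one such form.
\end{proof}

\subsection{The sieve}

\begin{Lemma}\label{lem:sieve}
With $f$ running over all sextic forms over $\FF_q$, we have
\[
|U_{2,6}(\FF_q)|\equiv\sum_{|S|\leq9}\mu(S)\,|\{f:S\subset\Sing f\}|.
\]
\end{Lemma}
\begin{proof}
On the right, a smooth $f$ is counted once. A singular $f$ is counted zero times if $Z(\Sing f,t)^{-1}$ is a polynomial of degree at most $9$ vanishing at $t=1$. This covers $f=0$ and the reduced sextics with at most nine singular points. It also covers the sextics whose multiple components form a line or a conic, since these have at most six isolated singular points.

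The singular points of a reduced sextic impose independent conditions on sextics, by the theory of adjoints. At a general member of a family of reduced sextics, the tangent space to the family consists of forms vanishing at the singular points. So the reduced forms with at least ten singular points form a set of dimension at most $28-10=18$.

There remain the forms $cE^2$, with $E$ a reduced cubic. Here the pairs $(f,S)$ form a family of dimension at most $18$, unless $E$ is smooth and $|S|=9$. That part is a polynomial by Lemma~\ref{lem:cubics}.
\end{proof}

A \emph{relation} on $S$ is a linear form on $\bigoplus_{P\in S}\OO(6)/\mathfrak m_P^2\OO(6)$ which vanishes on all sextics. Its \emph{support} is the set of points where its component is non-zero. By linear algebra, Lemma~\ref{lem:sieve} becomes
\begin{equation}\label{eq:relations}
|U_{2,6}(\FF_q)|\equiv\sum_{(S,\phi)}\mu(S)\,q^{28-3|S|},
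\end{equation}
where $|S|\leq9$ and $\phi$ runs over the $\FF_q$-rational relations on $S$.

\begin{Lemma}\label{lem:conic}
The terms of \eqref{eq:relations} in which the support of $\phi$ lies on a conic add up to a Laurent polynomial in $q$.
\end{Lemma}
\begin{proof}
This is clear for $\phi=0$, so let $\phi$ have support $S_0\neq\emptyset$. Two double points impose independent conditions in degree at least $3$. Hence $S_0$ lies on a unique line, or else on a unique conic. Indeed, otherwise some line would contain all but one or two of the points, and multiplying $\phi$ by the square of its equation would give a relation for quartics at those points.

We claim that for a set $S'$ on a reduced conic $B$, the dimension of the space of relations depends only on how $S'$ is distributed over the components and the node of $B$. This is a special case of results of Harbourne \cite{harbourne}, and we recall the argument. Let $\pi$ be the blowup of $S'$, with exceptional curves $e_i$, and put $B'=\pi^*B-\sum e_i$. The sextics singular along $S'$ are the sections of $2H+2B'$. Successively remove components of $2B'$ on which the class has negative degree. This does not change the space of sections, and it ends with a nef and big class $L$ which depends only on the distribution. Adding a general line to $B'$ gives an anticanonical cycle $D$. On it $L$ is nef of positive degree, so $\HH^1(D,L)=0$. The higher cohomology of $L-D$ vanishes by Kawamata--Viehweg. Thus $h^0(L)=\chi(L)$, which proves the claim.

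By inclusion--exclusion, the number of relations with support exactly $S_0$ is a polynomial in $q$ depending only on the distribution of $S_0$ and the action of Frobenius on it. The number of lines or conics of each type is a polynomial in $q$. So is the number of pairs $S_0\subset S$ with prescribed distribution and cycle types.
\end{proof}

The next lemma uses the vector bundle method of Reider and Lazarsfeld \cite{lazarsfeld}.

\begin{Lemma}\label{lem:halphen}
Let $\phi$ be a relation on at most nine points whose support is not on a conic. Let $Z$ be the smallest subscheme through which $\phi$ factors. Then $Z$ consists of nine subschemes of length two, and it is the complete intersection of a reduced cubic and a sextic.
\end{Lemma}
\begin{proof}
The scheme $Z$ has length at most two at each point. By minimality, the class $\phi\in\HH^1(\mathcal I_Z(6))^*=\mathrm{Ext}^1(\mathcal I_Z(9),\OO)$ defines a locally free extension
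\[
0\to\OO\to\mathcal E\to\mathcal I_Z(9)\to0.
\]
We have $c_1^2=81>72\geq4c_2$. By Bogomolov's theorem there is an exact sequence
\[
0\to\OO(9-e)\to\mathcal E\to\mathcal I_{Z'}(e)\to0
\]
with $e\leq4$ and $Z'$ finite. The section of $\mathcal E$ vanishes only on $Z$, so its image in $\mathcal I_{Z'}(e)$ is non-zero and defines a curve of degree $e$ containing $Z$. By hypothesis $e\geq3$. The inequality $e(9-e)+\deg Z'=\deg Z\leq18$ now forces $e=3$, $Z'=\emptyset$ and $\deg Z=18$. Hence $\mathcal E=\OO(6)\oplus\OO(3)$. The cubic is reduced, since the support is not on a conic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:precise}(3)]
A complete intersection $Z$ as in Lemma~\ref{lem:halphen} lies on a unique cubic $E$. By the Cayley--Bacharach theorem it carries a relation which is unique up to scalars and factors through no smaller subscheme.

Suppose that $E$ is singular, so that it moves in a family of dimension $8$. Each of the nine pieces of $Z$ moves on $E$ with at most one parameter. At least one piece lies in the smooth locus, and the condition $Z\sim6H$ determines it from the others up to finitely many choices. So these relations form a family of dimension at most $8+8+1=17$. They are weighted by $q$ in \eqref{eq:relations}, and their contribution is negligible.

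If $E$ is smooth, then $Z$ is a divisor $2S\sim6H$, and the nine points of $S$ cannot lie on a conic. By Lemmas~\ref{lem:conic} and~\ref{lem:cubics},
\[
|U_{2,6}(\FF_q)|\equiv q(q-1)\sum_E\sum_{2S\sim6H}\mu(S)\equiv q\,|\GL_3(\FF_q)|\,a(q).
\]
As $q\,|\GL_3(\FF_q)|$ is monic of degree $10$, the coefficient of $x^{19}y^{10}$ is $1$.
\end{proof}

\section{Proof of Theorem \ref{theo:plane}}

The cases $d\leq3$ are classical. For $d=4$ we have $|M_{2,4}(\FF_q)|=q^6+1$ by \cite{loo93,bergstrom}. Gorinov \cite{gorinov} proved that $U_{2,5}(\CC)$ has the Betti numbers of $\GL_3(\CC)$. Peters and Steenbrink \cite{ps} proved that $\HH^*(U_{n,d})\cong\HH^*(\GL_{n+1})\otimes\HH^*(M_{n,d})$ for $d\geq 3$. So $M_{2,5}$ has the rational cohomology of a point, and it has $q^{12}$ points outside finitely many characteristics.

For $d=6$, a polynomial count would make the Hodge--Deligne polynomial a polynomial in $xy$, contrary to Theorem~\ref{theo:precise}(3). For $d\geq7$ the Galois action on $V_{2,d}$ is non-trivial, by Theorem~\ref{theo:precise}(1) and Proposition~\ref{prop:octic}. We conclude by Lemma~\ref{lem:count} with $e=1$.\qed

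\section{Cubic fourfolds}\label{sec:fourfolds}

Let $\Lambda$ be the primitive middle cohomology lattice of a cubic fourfold. It is the unique even lattice of signature $(20,2)$ and determinant $3$ \cite{nikulin}. Put
\[
\cD=\{[z]\in\PP(\Lambda\otimes\CC):z\cdot z=0,\ z\cdot\bar z<0\}.
\]
This is the space of oriented negative definite planes in $\Lambda\otimes\RR$, and it has two components. A \emph{root} is a vector of norm $2$. A \emph{long root} is a vector $w$ of norm $6$ with $w/3\in\Lambda^*$.

\begin{Theorem}[Voisin \cite{voisin}, Laza \cite{laza}, Looijenga \cite{loo09}]
The period map identifies the open subset of $\Mb_{5,3}$ of cubics with at worst simple singularities with the quotient by $O(\Lambda)$ of the complement in $\cD$ of the hyperplanes orthogonal to long roots. The smooth cubics correspond to the points which are in addition orthogonal to no root.
\end{Theorem}

Conjugating the equation of a cubic exchanges $\HH^{3,1}$ and $\HH^{1,3}$. So complex conjugation on the moduli space is induced by $z\mapsto\bar z$, which reverses the orientation of each plane.

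\subsection{A rigid point}
Let $T=A_2(-2)$. The discriminant group of $D_{20}$ and the $2$-part $\frac12T/T$ of the discriminant group of $T$ are both isomorphic to $(\ZZ/2\ZZ)^2$. In each of them, all three non-zero elements have norm $1$ modulo $2$. Gluing along these groups gives an even lattice of signature $(20,2)$ and determinant $3$. So $D_{20}$ and $T$ embed in $\Lambda$ as orthogonal complements of each other. Let $z\in\cD$ be the plane $T\otimes\RR$ with either orientation.

\begin{Lemma}\label{lem:D20}
The point $z$ defines a rigid point $x$ of type $D_{20}$. We have $\eps_x\neq0$, and complex conjugation fixes $x$ and acts on $\eps_x$ by $-1$.
\end{Lemma}
\begin{proof}
The vectors of $\Lambda$ orthogonal to $z$ are those of $D_{20}$. None of them is a long root, since $D_{20}^*$ has no vector of norm $2/3$. Hence a neighbourhood of $z$ in $\cD$, with the action of its stabiliser, is a chart of type $D_{20}$.

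An isometry of $\Lambda$ preserving $T$ is a pair of isometries of $D_{20}$ and $T$ which induce the same permutation of the three non-zero glue classes. An isometry of $D_{20}$ induces the identity if it lies in the Weyl group, and a transposition if it flips the Dynkin diagram. The group $O(T)=S_3\times\{\pm1\}$ induces all permutations, and the transpositions come exactly from the elements of determinant $-1$.

So the stabiliser of $z$ acts trivially on the diagram. Moreover there is an isometry sending $\bar z$ to $z$, and it flips the diagram. Since $z\mapsto\bar z$ preserves every mirror, the claims follow from Lemma~\ref{lem:sign}.
\end{proof}

\subsection{The adjacent curve}

\begin{Lemma}\label{lem:D18}
Complex conjugation acts trivially on $\HH^0(\eps_Y)$, where $Y$ is the unique curve adjacent to $x$.
\end{Lemma}
\begin{proof}
Write the roots of $D_{20}$ as $\pm e_i\pm e_j$. Let $R'=A_1+D_{18}$ consist of $\pm(e_1-e_2)$ and the roots with $i,j\geq3$. A dense part of $Y$ is the image of an open subset of the disc $\Delta\subset\cD$ through $z$ orthogonal to $R'$.

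Choose $\alpha\in T$ of norm $-4$. Then $w=\alpha+e_1+e_2$ has norm $-2$ and is orthogonal to $R'$. The reflection $s_w$ lies in $O(\Lambda)$, fixes $R'$ pointwise and exchanges the two components of $\cD$. Hence $z'\mapsto s_w(\bar z')$ is a lift of complex conjugation which preserves $\Delta$ and every mirror of $R'$. It is an antiholomorphic involution of the disc, so it fixes an arc. A general point of this arc gives a real point $y\in Y$ at which conjugation acts trivially on $\eps_y$. A section of $\eps_Y$ is determined by its value at $y$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:precise}(2) and~\ref{theo:cubic}]
The statement about $V_{2,8}$ is Proposition~\ref{prop:octic}. By Lemmas~\ref{lem:D20} and~\ref{lem:D18}, Proposition~\ref{prop:criterion} applies to $X=\{x\}$ and the group generated by complex conjugation. So conjugation acts non-trivially on $V_{5,3}$. By Lemma~\ref{lem:count}, the space $U_{5,3}$ does not have polynomial count.
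\end{proof}

\end{document}
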